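\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\DD{\mathcal D^{2,t+1}(\R^n)}
\def\na{\nabla}
\def\ep{\varepsilon}
\def\deGNS{\delta_{\rm GNS}}
\def\hatde{\hat\delta_{\rm GNS}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}}

\title{Stability of the sharp Gagliardo--Nirenberg--Sobolev inequality with constants of optimal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}: 26D10, 46E35.}
\footnotetext{\emph{Key words and phrases}: Gagliardo--Nirenberg--Sobolev inequality, stability estimates, dimensional dependence, fast diffusion equation.}}

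\begin{abstract}
Combining a truncation argument with the fast diffusion flow, we prove gradient stability for the sharp Gagliardo--Nirenberg--Sobolev inequalities of Del Pino and Dolbeault in every dimension $n\geq2$ and for every admissible exponent $t>1$, with no sign or decay assumption. The stability constant is $t/(t-1)$ times a universal number, and this order is optimal for each pair $(n,t)$. We also extend Nguyen's stability estimate to the whole subcritical range and determine its best constant up to universal factors.
\end{abstract}

\section{Introduction}

Let $n\geq 2$. We call $t$ \emph{admissible} if $1<t<\infty$ and $(n-2)t\leq n$. The sharp Gagliardo--Nirenberg--Sobolev (GNS) inequality of Del Pino and Dolbeault \cite{DD} reads
\begin{equation}\label{eq:DD}
\|u\|_{2t}\leq G_{n,t}\|\na u\|_2^{\theta}\,\|u\|_{t+1}^{1-\theta},\qquad \theta=\frac{n(t-1)}{t[n+2-(n-2)t]},
\end{equation}
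for $u\in\DD=\{u\in L^{t+1}(\R^n):\na u\in L^2(\R^n)\}$. With the best constant $G_{n,t}$, equality holds exactly on
\[
\M=\{c\,v_{a,x_0}: c\in\R,\ a>0,\ x_0\in\R^n\},\qquad v_{a,x_0}(x)=(1+a^2|x-x_0|^2)^{-\frac1{t-1}}.
\]
We write $v=v_{1,0}$. The family \eqref{eq:DD} joins the logarithmic Sobolev inequality ($t\to1$) to the Sobolev inequality ($t=n/(n-2)$) or, in the plane, to Onofri's inequality ($t\to\infty$).

The stability problem asks how far from $\M$ an almost extremal function can be. For the Sobolev inequality it was solved by Bianchi and Egnell \cite{BE} through a compactness argument. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} found a computable constant with the optimal dependence on $n$, and deduced dimension-free stability for the logarithmic Sobolev inequality. For the $L^p$ Sobolev inequality, see \cite{CFMP,FZ}. The optimal dimensional order for that inequality was recently obtained by Zhou and Zou \cite{ZZ}, and for the Caffarelli--Kohn--Nirenberg inequalities by Li and Wei \cite{LW}.

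Less is known about the intermediate inequalities \eqref{eq:DD}. Carlen and Figalli \cite{CF} treated $n=2$, $t=3$ by lifting the problem to the Sobolev inequality in $\R^4$, and Seuffert \cite{Se} carried their method over to other exponents. These results control $u^{2t}$ in $L^1$. Nguyen \cite{Ng} strengthened them to a control of both $\na u$ and $u^{(t+1)/2}$ in $L^2$, for nonnegative $u$ and $1<t<(2n+1)/(2n-3)$. The lifting adds
\[
m=\frac{2\,[n-(n-2)t]}{t-1}
\]
dimensions, and Nguyen's range is $m>1$. The constants in these works come from compactness, although \cite{DEFFL} can be used in place of \cite{BE} when $m$ is an integer. Dolbeault and Toscani \cite{DT} obtained an explicit remainder term, of the order of the square of the relative entropy. Bonforte, Dolbeault, Nazaret and Simonov \cite{BDNS} cover all admissible exponents and control a relative Fisher information with the optimal power. Their constant is computable, but depends on $u$ through the quantity $\sup_{r>0}r^{4t/(t-1)-n}\int_{|x|>r}|u|^{2t}dx$, which must be finite.

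Here we prove an estimate which holds for all functions and all admissible exponents, and whose constant has the right order in both parameters. For $u\not\equiv0$ let
\[
\deGNS[u]=\frac{G_{n,t}\|\na u\|_2^\theta\,\|u\|_{t+1}^{1-\theta}}{\|u\|_{2t}}-1.
\]
Put $m_*=\min\{1,m\}$. For real-valued $u$, the power $u^{(t+1)/2}$ means $|u|^{(t-1)/2}u$.

\begin{theorem}\label{thm:1}
There is a universal constant $C$ such that, for every $n\geq2$, every admissible $t$ and every nonzero $u\in\DD$,
\begin{equation}\label{eq:main}
\inf_{w\in\M}\left(\frac{\|\na u-\na w\|_2^2}{\|\na u\|_2^2}+m_*\frac{\|u^{\frac{t+1}2}-w^{\frac{t+1}2}\|_2^2}{\|u\|_{t+1}^{t+1}}\right)\leq C\,\frac t{t-1}\,\deGNS[u].
\end{equation}
For each such pair $(n,t)$, the estimate is false with $C<1$, even if only the first term is kept. If $m>0$, the same is true of the second term.
\end{theorem}

The constant $C$ can be computed from the proof, but we do not evaluate it. At $t=n/(n-2)$ one has $t/(t-1)=n/2$, and \eqref{eq:main} is the Sobolev stability theorem of \cite{DEFFL}, which our proof does not use.

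As a consequence we find the optimal power of the asymmetry
$\lambda_{\rm GNS}[u]=\inf_{w\in\M}\|u-w\|_{2t}^{2t}/\|u\|_{2t}^{2t}$. Set
\[
N=n+m,\qquad \gamma=1-\frac2N=\frac{t+1}{t[2(1-\theta)+(t+1)\theta]},\qquad q=2t\gamma .
\]

\begin{corollary}\label{cor}
For $n\geq2$ and admissible $t$, we have $\lambda_{\rm GNS}[u]^\gamma\leq C(n,t)\,\deGNS[u]$ for all nonzero $u\in\DD$. No smaller exponent can replace $\gamma$.
\end{corollary}

For $m>1$ the inequality is proved in \cite{Ng}, where $1/t$ is proposed as the sharp exponent. Since $\gamma>1/t$ whenever $m>0$, that exponent is valid only in the Sobolev case.

We turn to the formulation of \cite[Theorem 1.1]{Ng}. There the amplitude and the scale are fixed by
\begin{equation}\label{eq:norm}
\|u\|_{2t}=\|v\|_{2t},\qquad \frac{t^2-1}{2n}\|\na u\|_2^2=\|u\|_{t+1}^{t+1},
\end{equation}
only translations are allowed, and the deficit is $\hatde[u]=\|u\|_{2t}^q\big((1+\deGNS[u])^q-1\big)$.

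\begin{theorem}\label{thm:2}
Let $n\geq2$, $t>1$ and $(n-2)t<n$. Let $K_{n,t}$ be the smallest constant such that
\begin{equation}\label{eq:second}
\inf_{x_0\in\R^n}\left(\frac{\|\na u-\na v_{1,x_0}\|_2^2}{\|\na v\|_2^2}+\frac{\|u^{\frac{t+1}2}-v_{1,x_0}^{\frac{t+1}2}\|_2^2}{\|v\|_{t+1}^{t+1}}\right)\leq K_{n,t}\,\frac{\hatde[u]}{\|v\|_{2t}^q}
\end{equation}
for all nonnegative $u\in\DD$ satisfying \eqref{eq:norm}. Then, with universal constants $c,C>0$,
\[
c\,\frac{t}{t-1}\,\Theta\leq K_{n,t}\leq C\,\frac t{t-1}\,\Theta,\qquad \Theta=1+\frac{\sqrt n}m+\sqrt{\frac{n}{m\ln(e+n/m)}}\,.
\]
\end{theorem}

In particular, Nguyen's estimate holds for every subcritical exponent, and for fixed $n\geq 3$ its constant blows up exactly like $1/m$ at the Sobolev exponent.

Our proofs do not lift the problem to a higher dimension. From \cite{DEFFL} we borrow two ideas: cutting a perturbation according to its size, and passing from local to global estimates along a continuous path on which the deficit does not increase. The path in \cite{DEFFL} relies on conformal invariance, which is not available here. We use instead the fast diffusion flow, whose monotonicity also underlies \cite{DT,BDNS}. We need no rate of convergence, and this is why no decay assumption appears. Locally, one cut at height $2v$ suffices: the nonlinear errors on both sides of the cut are absorbed by \eqref{eq:DD} itself. This argument is uniform for bounded $t$, which includes all $n\geq3$. The regime $n=2$, $t\to\infty$ needs a separate argument, part of which adapts the localization behind Aubin's improved Moser--Trudinger inequality \cite{Au}.

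Theorem \ref{thm:1} and Corollary \ref{cor} are proved in \S2, and Theorem \ref{thm:2} in \S3.

\section{Proof of Theorem \ref{thm:1}}

\subsection{From the deficit to a weighted Dirichlet form}

Let $k=1/(t-1)$ and $\beta=2t/(t-1)=2k+2$. Then
\[
m=2(\beta-n),\qquad N=2\beta-n,\qquad \beta\leq N\leq2\beta-2,\qquad 2\leq q<4.
\]
Define
\[
A(u)=\frac{\|\na u\|_2^2}{\|\na v\|_2^2},\quad B(u)=\frac{\|u\|_{t+1}^{t+1}}{\|v\|_{t+1}^{t+1}},\quad M(u)=\frac{\|u\|_{2t}^{2t}}{\|v\|_{2t}^{2t}},\quad D(u,w)=\frac{\|u^{\frac{t+1}2}-w^{\frac{t+1}2}\|_2^2}{\|v\|_{t+1}^{t+1}} .
\]
Inequality \eqref{eq:DD} becomes
\begin{equation}\label{eq:ABM}
A^{n/N}B^{m/N}=(1+\deGNS)^qM^\gamma\geq M^\gamma .
\end{equation}
The map $u\mapsto a^{n/2t}u(a\,\cdot)$ preserves $M$ and multiplies $A$ and $B$ by $a^{m/\beta}$ and $a^{-n/\beta}$. Hence a multiplication and a dilation bring any nonzero $u$ to $M=1$, $A=B$, which is \eqref{eq:norm}. We then call $u$ \emph{normalized}. Whenever $M(u)=1$, the arithmetic--geometric mean inequality gives
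\begin{equation}\label{eq:Delta}
\Delta(u):=nA(u)+mB(u)-N\geq N\big((1+\deGNS[u])^q-1\big),
\end{equation}
with equality if $u$ is normalized.

Let $\psi(x)=x-1-\ln x$. Note that $\psi(x)\geq\max\{0,x/2-1\}$ and
\begin{equation}\label{eq:psi}
|x-1|\leq C\big(\sqrt{\psi(x)}+\psi(x)\big).
\end{equation}

\begin{lemma}\label{lem:slack}
Let $\lambda_1,\lambda_2>0$ satisfy $\lambda_1^n\lambda_2^m=1$. For every nonzero function in $\DD$,
\begin{align*}
n\lambda_1A+m\lambda_2B-NM&\geq M\Big[n\psi\Big(\frac{\lambda_1A}M\Big)+m\psi\Big(\frac{\lambda_2B}M\Big)+2\ln\frac1M\Big]\\
&\geq\frac12(\lambda_1A+m_*\lambda_2B)+2M\Big(\ln\frac1M-1\Big).
\end{align*}
The first inequality is an equality on $\M$.
\end{lemma}
\begin{proof}
By \eqref{eq:ABM}, $(\lambda_1A/M)^n(\lambda_2B/M)^m\geq M^{-2}$, with equality on $\M$. Taking logarithms gives the first inequality. The second follows from the lower bound on $\psi$.
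\end{proof}

Put $P=1+|x|^2$, so that $v=P^{-k}$. Let $Z=\|v\|_{2t}^{2t}$ and
\[
d\mu=Z^{-1}P^{-\beta}dx,\qquad \E(f)=\int P^2|\na f|^2d\mu=\frac1Z\int v^2|\na f|^2dx .
\]
A norm without subscript is that of $L^2(\mu)$. Under the probability measure $\mu$, the variable $y=1/P$ has the law ${\rm Beta}(N/2,n/2)$. In particular
\[
\bar P:=\int Pd\mu=\frac{2(\beta-1)}{N-2},\qquad \|\na v\|_2^2=n\kappa Z,\quad\text{where}\quad\kappa=\frac{4k^2}{N-2}.
\]
Since $-{\rm div}\,\na v=(2k\beta P^{-2}-kmP^{-1})v$, integration by parts and density give, for $vf\in\DD$,
\begin{equation}\label{eq:ground}
n\kappa A(vf)=\E(f)+\int(2k\beta-kmP)f^2d\mu,\qquad B(vf)=\frac1{\bar P}\int P|f|^{t+1}d\mu .
\end{equation}
We shall use the relations
\begin{equation}\label{eq:rel}
2k\beta-km\bar P=n\kappa,\quad \frac{k\bar P}\kappa=\frac{t+1}2,\quad \frac{2k\beta}\kappa=N+n-(n-2)t\leq N+2 .
\end{equation}
As $P\geq1$, \eqref{eq:ground} also gives
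\begin{equation}\label{eq:Aup}
n\kappa A(vf)\leq\E(f)+2kn\|f\|^2 .
\end{equation}

Let $V_0$ be the span of $1,x_1/P,\dots,x_n/P$, and let $V$ be the span of $V_0$ and $1/P$.

\begin{lemma}\label{lem:gap}
Let $vr\in\DD$. Then $\E(r)\geq\beta\,{\rm Var}_\mu(r)$, and
\[
\E(r)+m\|r\|^2\geq\begin{cases}\frac92\beta\|r\|^2&\text{if } r\perp V,\\[2pt] \min\{\frac92\beta,\,4\beta+m\}\|r\|^2&\text{if } r\perp V_0,\end{cases}
\]
with orthogonality in $L^2(\mu)$. Moreover, $\E(\chi)\leq C\beta\|\chi\|^2$ and $\|\chi\|_{L^4(\mu)}\leq C\|\chi\|$ for $\chi\in V$, with a universal $C$.
\end{lemma}
\begin{proof}
Expand $r$ in spherical harmonics on $S^{n-1}$. On a coefficient $\phi(y)$ of degree $\ell$, the form $\E$ is
\[
\int\Big(4y(1-y)\phi'^2+\frac{\ell(\ell+n-2)}{y(1-y)}\phi^2\Big)d\mu .
\]
Define $\sigma\in[0,\ell]$ by $\sigma(\sigma+N-2)=\ell(\ell+n-2)$. The substitution $\phi=y^{\sigma/2}(1-y)^{\ell/2}\varphi$ turns this form into the Jacobi form for ${\rm Beta}(N/2+\sigma,n/2+\ell)$, shifted by a constant. There are no boundary terms, because $C_0^\infty(\R^n\setminus\{0\})$ is dense in $\DD$. Jacobi polynomials diagonalize the new form \cite[\S2.7.4]{BGL}, so the eigenvalues are
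\[
j(j+2\beta-2),\qquad j=\ell+\sigma+2i,\quad i=0,1,2,\dots
\]
This proves the variance bound.

For $\ell=0$ the first three eigenvalues are $0$, $4\beta$ and $8\beta+8$, and the first two eigenfunctions span the same space as $1$ and $y$. For $\ell\geq2$ we have $\sigma\geq2n/N\geq n/\beta$, so every eigenvalue is at least $4\beta+2n=6\beta-m$.

For $\ell=1$ we have $1/(N-1)\leq\sigma\leq1$, and the first two eigenvalues are at least $2\beta-1$ and $6\beta+3$. The constraint is $\phi\perp\sqrt{y(1-y)}$. Let $\vartheta$ be the angle between $\sqrt{y(1-y)}$ and the ground state $y^{\sigma/2}(1-y)^{1/2}$, and let $\mathbb E$ be the expectation for ${\rm Beta}(N/2+1,n/2+1)$. By Jensen's inequality,
\[
\cos^2\vartheta=\frac{(\mathbb Ey^{(\sigma-1)/2})^2}{\mathbb Ey^{\sigma-1}}\geq(\mathbb Ey\;\mathbb Ey^{-1})^{\sigma-1}\geq\Big(1+\frac2N\Big)^{\sigma-1}\geq1-\frac{2(N-2)}{N(N-1)}\geq\frac58 .
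\]
So at most $3/8$ of $\|\phi\|^2$ lies on the ground state. The Rayleigh quotient of $\phi$ is therefore at least $\frac38(2\beta-1)+\frac58(6\beta+3)\geq\frac92\beta$.

By orthogonality and rotation invariance, it suffices to check the last assertion on $y-\int y\,d\mu$ and on $x_1/P$. The first is an eigenfunction with eigenvalue $4\beta$, and a Beta law with both parameters at least $1$ has kurtosis at most $9$. For the second, $\E(x_1/P)\leq1$ and $\|x_1/P\|^2=N/(4\beta(\beta+1))$. Finally, $x_1/P$ is the product of the independent variables $\sqrt{y(1-y)}$ and $x_1/|x|$, whose fourth moments are at most $4$ and $3$ times their squared second moments.
\end{proof}

\subsection{Controlling the distance along the fast diffusion flow}

Let $\mathcal P=\{u\in\DD:u\geq0,\ M(u)=1\}$ and $w_{a,x_0}=a^{n/2t}v_{a,x_0}\in\mathcal P$.

We recall some known facts; see \cite{CV} and \cite[Chapter 2]{BDNS}. Let $\alpha=(t+1)/(2t)$, so that $1-1/n\leq\alpha<1$ and $\alpha>n/(n+2)$. Consider
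\[
\partial_\tau\rho+{\rm div}\big(\rho\,(\na\rho^{\alpha-1}-2x)\big)=0
\]
with a smooth positive initial datum of mass $Z$ which equals $v^{2t}$ outside a ball. The solution is positive, has constant mass, is continuous from $[0,\infty)$ to $L^1$, and converges to $v^{2t}$ in $L^1$. The functionals
\[
\mathcal F=\frac1{\alpha-1}\int\big(\rho^\alpha-v^{t+1}-\alpha P(\rho-v^{2t})\big)dx,\qquad \mathcal I=\frac\alpha{1-\alpha}\int\rho\,|\na\rho^{\alpha-1}-2x|^2dx
\]
satisfy $\mathcal F'=-\mathcal I$ and $\mathcal I'\leq-4\mathcal I$. Hence $\mathcal I-4\mathcal F$ is nonincreasing on $[0,\infty)$. Expanding the square shows that $\mathcal I-4\mathcal F=2Z\bar P\,\Delta(\rho^{1/2t})$.

\begin{lemma}\label{lem:path}
Let $d:\mathcal P\to\R$ be continuous for the $L^{2t}$ norm, with $d(v)=0$, and let $d_*,\Delta_*>0$. Suppose that no $u\in\mathcal P$ satisfies both $d(u)=d_*$ and $\Delta(u)<\Delta_*$. Then $\Delta(u)<\Delta_*$ implies $d(u)<d_*$.
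\end{lemma}
\begin{proof}
Otherwise some $u\in\mathcal P$ has $\Delta(u)<\Delta_*$ and $d(u)>d_*$. These conditions are open in $\DD$, so by approximation we may take $u$ smooth, positive and equal to $v$ outside a ball. Run the flow from $u^{2t}$. The path $\rho^{1/2t}$ is continuous in $L^{2t}$, converges to $v$, and stays in $\{\Delta<\Delta_*\}$. Along it $d$ takes the value $d_*$, a contradiction.
\end{proof}

We shall build $d$ from the overlaps $\int u^jw_{a,x_0}^{2t-j}dx$, with $j=t$ or $j=1$. Such an overlap is a positive $C^1$ function of $(\ln a,x_0)$ which vanishes at infinity, so it has a maximum. The parameter derivatives of $\ln w_{a,x_0}$ at $(1,0)$ span the elements of $V$ with mean zero. Thus, if the maximum is attained at $(1,0)$,
\begin{equation}\label{eq:orth}
\int(u/v)^j\chi\,d\mu=0\qquad\text{for all }\chi\in V\text{ with }\int\chi\,d\mu=0 .
\end{equation}
If we maximize over $x_0$ only, with $a=1$, the same holds with $V_0$ in place of $V$.

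\subsection{The estimate for bounded $t$}

Fix $T\geq3$ and assume $t\leq T$. In this subsection $c,C>0$ depend only on $T$. The numbers $\beta$, $N$, $N-2$ and $\kappa$ are all comparable to $k$, and $1\leq\bar P\leq C$.

For a constant $\ep_1\in(0,2/(T-1))$ chosen below, we distinguish two cases.
\begin{itemize}
\item[] \emph{Case I: $m\geq\ep_1n$.} Let $\mathcal W=\{w_{1,x_0}:x_0\in\R^n\}$.
\item[] \emph{Case II: $m<\ep_1n$.} Let $\mathcal W=\{w_{a,x_0}:a>0,\ x_0\in\R^n\}$.
\end{itemize}
In Case II we have $n\geq3$, and $k$ is comparable to $n$.

\begin{proposition}\label{prop:bounded}
There are $\Delta_*,C>0$, depending only on $T$, such that for every $u\in\mathcal P$ with $\Delta(u)<\Delta_*$ there is $w\in\mathcal W$ with $A(u-w)+m_*D(u,w)\leq C\Delta(u)$.
\end{proposition}

\begin{proof}
Let $H^2=H(u)^2=\min_{w\in\mathcal W}Z^{-1}\|u^t-w^t\|_2^2$, attained at $w=w_{a,x_0}$. Until Step 6 we assume $\Delta=\Delta(u)\leq1$ and $H\leq H_0$. We write $o(1)$ for quantities that tend to zero with $H_0$, uniformly in $n$, $t\leq T$ and $u$. The constants $c,C$ in Case II will not depend on $\ep_1$. We fix $\ep_1$ first and $H_0$ afterwards.

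Let $\tilde u(x)=a^{-n/2t}u(x_0+x/a)$, $\lambda_1=a^{m/\beta}$ and $\lambda_2=a^{-n/\beta}$. Then $\lambda_1^n\lambda_2^m=1$ and
\[
\Delta=n\lambda_1A(\tilde u)+m\lambda_2B(\tilde u)-N,\qquad \Delta_0:=\Delta(w)=n\psi(\lambda_1)+m\psi(\lambda_2).
\]
Write
\[
f=\tilde u/v=1+r+h,\qquad r=\min\{f,2\}-1\in[-1,1],\qquad h=(f-2)_+ .
\]
Let $A_2,B_2,M_2$ be the values of $A,B,M$ at $vh$. Set $A_1=A(\tilde u)-A_2$, $B_1=B(\tilde u)-B_2$, $M_1=1-M_2$ and $\Delta_2=n\lambda_1A_2+m\lambda_2B_2-NM_2$. We shall bound $\eta=\eta_1+\eta_2$, where
\[
\eta_1=\|r\|^2+\frac{\E(r)}k,\qquad \eta_2=\lambda_1A_2+m_*\lambda_2B_2+M_2\ln\frac1{M_2}.
\]

\step{Step 1: The large part and the quadratic term.} The function $g=f^t-1$ satisfies $\|g\|=H$, $\int g\,d\mu=-H^2/2$, and pointwise
\[
|r|\leq|f-1|\leq|g|,\quad h^t\leq|g|,\quad g^2\leq C(r^2+h^{2t}),\quad |g-tr|\leq C|g|^{3/2}.
\]
Thus $\|r\|^2\leq H^2$ and $M_2\leq H^2$. Together with Lemma \ref{lem:slack}, this gives, for small $H_0$,
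\begin{equation}\label{eq:large}
H^2\leq C\eta,\qquad M_2=o(1)\eta,\qquad \Delta_2\geq\eta_2/2 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $V_0$ in Case I and onto $V$ in Case II. By \eqref{eq:orth}, $\Pi g=-H^2/2$. For $\chi\in V$ we have $\int|g|^{3/2}|\chi|d\mu\leq H^{3/2}\|\chi\|_{L^4(\mu)}$. So Lemma \ref{lem:gap} gives $\|\Pi r\|^2\leq CH^3=o(1)\eta$.

Consider $Q(\phi)=\E(\phi)-(4\beta-m)\|\phi\|^2$. This form is bounded by $C(\E(\phi)+k\|\phi\|^2)$. By Lemma \ref{lem:gap} it is at least $c(\E(\phi)+k\|\phi\|^2)$ on the kernel of $\Pi$; in Case I we use here that $m\geq c\beta$. Since $\E(\Pi r)\leq Ck\|\Pi r\|^2$, it follows that
\begin{equation}\label{eq:Q}
Q(r)/\kappa\geq c\,\eta_1-C\|\Pi r\|^2\geq c\,\eta_1-o(1)\eta .
\end{equation}

\step{Step 2: The cubic term is negligible.} We apply the GNS inequality to $v\phi$ with $\phi=r^2\in[0,1]$. Let $S=M(v\phi)=\int|r|^{4t}d\mu\leq H^2$. By Lemma \ref{lem:slack}, \eqref{eq:ground}, \eqref{eq:rel} and $\frac2{t+1}\phi^{t+1}\leq\phi^2$,
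\[
2S\ln\frac1S\leq nA(v\phi)+mB(v\phi)-NS\leq\frac{\E(\phi)}\kappa+2\|\phi\|^2+N\int(\phi^2-\phi^{2t})d\mu .
\]
Here $\E(\phi)\leq4\E(r)$ and $N(\phi^2-\phi^{2t})\leq2N(t-1)\phi^2\ln(1/\phi)\leq Cr^2$. Hence $S\leq C\eta_1/\ln(1/H_0)$. H\"older's inequality now yields
\begin{equation}\label{eq:cubic}
\int|r|^3d\mu\leq(\|r\|^2)^{1-\frac1{4t-2}}S^{\frac1{4t-2}}=o(1)\eta_1 .
\end{equation}

\step{Step 3: Splitting the deficit.} For $p>2$ put
\[
\Phi_p(s)=\frac2p(s^p-1)-(s^2-1),\qquad R_p=\frac2p(f^p-h^p-1)-(f^2-h^2-1).
\]
Let $p\leq2T$. From $\Phi_p'(s)=2s(s^{p-2}-1)$ we get $|\Phi_p(1+r)-(p-2)r^2|\leq C(p-2)|r|^3$. Where $f\leq2$, we have $R_p=\Phi_p(1+r)\geq0$. Where $f>2$,
\[
0\leq\frac{dR_p}{df}=2(f^{p-1}-h^{p-1}-2)\leq4\big((p-1)f^{p-2}-1\big)\leq4(p-2)f^{p-1},
\]
so that $\Phi_p(1+r)\leq R_p\leq C(p-2)(|r|^3+h^p)$. Therefore $X=\int R_{2t}\,d\mu$ and $Y=\int PR_{t+1}\,d\mu$ are nonnegative, and by \eqref{eq:large} and \eqref{eq:cubic},
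\begin{equation}\label{eq:XY}
kX\leq CH^2,\qquad kX\leq2\|r\|^2+o(1)\eta,\qquad kY\geq\|r\|^2-o(1)\eta .
\end{equation}
Set
\[
J=\int(P-\bar P)(f^2-h^2-1)d\mu-\bar PX .
\]
We have $\E(f)=\E(r)+\E(h)$ and $\int(f^2-h^2)d\mu=1-M_2/t-X$. So \eqref{eq:ground} and \eqref{eq:rel} give the identities
\begin{align}
n(A_1-M_1)&=\frac1\kappa\big(\E(r)-2k\beta X-kmJ\big)+\frac{2n}\beta M_2,\notag\\
B_1-M_1&=\frac k\kappa(Y+J)+\frac{M_2}\beta .\label{eq:B1}
\end{align}
Since $\Delta=\Delta_2+M_1\Delta_0+\lambda_1n(A_1-M_1)+\lambda_2m(B_1-M_1)$, we obtain
\begin{equation}\label{eq:split}
\Delta\geq\Delta_2+M_1\Delta_0+\frac{\lambda_1}\kappa\big(\E(r)-2k\beta X\big)+\frac{km}\kappa\big(\lambda_2Y+(\lambda_2-\lambda_1)J\big).
\end{equation}
In Case I, $\lambda_1=\lambda_2=1$ and $\Delta_0=0$. Then \eqref{eq:large}, \eqref{eq:Q} and \eqref{eq:XY} give
\[
\Delta\geq\Delta_2+Q(r)/\kappa-o(1)\eta\geq c\,\eta .
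\]

\step{Step 4: Controlling the scale in Case II.} Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\int P\phi^2d\mu=\frac1Z\int\frac{(v\phi)^2}Pdx\leq\frac{4n\kappa}{(n-2)^2}A(v\phi)\leq CA(v\phi).
\end{equation}
As $\|f\|\geq1-H\geq1/2$, both $A(\tilde u)$ and $B(\tilde u)$ are at least $c$. Moreover $n\lambda_1A(\tilde u)+m\lambda_2B(\tilde u)\leq3n$. It follows in turn that $\lambda_1\leq C$, that $m\lambda_2\leq Cn$, that $\lambda_1=\lambda_2^{-m/n}\geq c$, and that $A(\tilde u)\leq C$. With \eqref{eq:Aup} we get
\[
A(\tilde u-v)\leq C\min\{1,\eta\}.
\]
We need two bounds on $J$. Note that $|f^2-h^2-1|\leq4|f-1|$ and
\[
\int\frac{(P-\bar P)^2}Pd\mu=\frac{n\bar P}{\beta(N-2)}\leq\frac Cn .
\]
The Cauchy--Schwarz inequality, \eqref{eq:hardy} and \eqref{eq:XY} therefore give
\begin{equation}\label{eq:J}
|J|\leq C\sqrt{\eta/n}.
\end{equation}
Since $N\geq3$, the Beta law gives $\int P^{5/4}d\mu\leq C$. Hence
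\[
\int P|f-1|d\mu\leq\Big(\int P^{5/4}d\mu\Big)^{1/2}\Big(\int P(f-1)^2d\mu\Big)^{3/8}\|f-1\|^{1/4}\leq CH^{1/4},
\]
so also $J=o(1)$. By \eqref{eq:psi} and $m\leq n$, we have $m|\lambda_2-\lambda_1|\leq C(\sqrt{m\Delta_0}+\Delta_0)$. Thus
\[
m|\lambda_2-\lambda_1|\,|J|\leq C\sqrt{\ep_1\Delta_0\,\eta}+o(1)\Delta_0 .
\]
Furthermore, $(\E(r)-2k\beta X)/\kappa\geq(c-C\ep_1)\eta_1-o(1)\eta$ by \eqref{eq:Q} and \eqref{eq:XY}. Insert these estimates in \eqref{eq:split} and use \eqref{eq:large}. For small $\ep_1$ and $H_0$ we obtain
\begin{equation}\label{eq:local}
\eta+\Delta_0+\Delta_2+m\lambda_2Y\leq C\Delta .
\end{equation}

\step{Step 5: Returning to the distances.} In both cases, $\eta+\Delta_0\leq C\Delta$ and $\lambda_1\leq C$. Also $m_*\lambda_2\leq C$, because $m\psi(\lambda_2)\leq\Delta_0$. By \eqref{eq:Aup},
\[
A(u-w)\leq2\lambda_1(A(vr)+A_2)\leq C\eta .
\]
Next, ${\rm div}(xP^{1-\beta})=(N-2)(\bar P-P)P^{-\beta}$. Since $r$ is bounded and $N>2$, we may integrate by parts:
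\[
(N-2)\int(P-\bar P)r^2d\mu=2\int Pr\,x\cdot\na r\,d\mu\leq2\Big(\E(r)\int Pr^2d\mu\Big)^{1/2}.
\]
Hence $\int Pr^2d\mu\leq C\eta_1$. As $(f^{(t+1)/2}-1)^2\leq C(r^2+h^{t+1})$, we conclude that
\[
m_*D(u,w)=m_*\lambda_2D(\tilde u,v)\leq Cm_*\lambda_2(\eta_1+B_2)\leq C\eta .
\]

\step{Step 6: Removing the assumption on $H$.} We have shown that $H\leq H_0$ and $\Delta\leq1$ imply $H^2\leq C\Delta$. Apply Lemma \ref{lem:path} with $d=H$, $d_*=H_0$ and $\Delta_*=\min\{1,H_0^2/C\}$. It shows that $H<H_0$ whenever $\Delta<\Delta_*$.
\end{proof}

\subsection{The estimate in the plane for large $t$}

Here $n=2$, $k$ is small, and all constants are universal. We have $m=4k$, $\kappa=k$, $Z=\pi/(\beta-1)$ and $\bar P=(t+1)/2$. Let
\[
d\nu=\frac P{\bar P}\,d\mu=\frac{2k}\pi P^{-1-2k}dx .
\]
For a nonzero $u=vf\geq0$ write $\delta=\deGNS[u]$, $U=\|f\|_{L^{t+1}(\nu)}=B(u)^{1/(t+1)}$ and $s=\int f\,d\mu$. Then \eqref{eq:ground} and \eqref{eq:ABM} read
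\begin{equation}\label{eq:plane}
A=\frac{\E(f)}{2k}+\beta\|f\|^2-(\beta-1)\int f^2d\nu,\qquad AU^{2\beta-2}=(1+\delta)^{2\beta}M^{2k}.
\end{equation}
The following quantity is unchanged when $u$ is multiplied by a positive constant:
\[
\zeta=\ln\frac{AU^{2\beta-2}}{s^{2\beta}}=2\beta\ln\frac{(1+\delta)M^{1/2t}}s\geq0 .
\]

\begin{lemma}\label{lem:tail}
Let $U=1$. As $k+\zeta\to0$ we have, uniformly in $u$,
\[
s=1+o(1),\qquad \E(f)\leq(2+o(1))k\zeta,\qquad A(u-v)+mD(u,v)\leq C\zeta .
\]
\end{lemma}
\begin{proof}
Put $E=\E(f)/(2k)$ and $\xi=1-\int f^2d\nu=\int\Phi_{t+1}(f)d\nu\geq0$. Since $\mu\leq\bar P\nu$, we have $s\leq\bar P^{1/(t+1)}\leq2$. So $A=e^\zeta s^{2\beta}\leq C$ and $E\leq C$.

From ${\rm div}(x/P)=2P^{-2}$ we get $\int u^2P^{-2}dx\leq\|\na u\|_2(\int u^2P^{-1}dx)^{1/2}$. This says that $\|f\|^4\leq(1+2k)A(1-\xi)$. As $\|f\|\geq s$, it follows that $(1+2k)(1-\xi)\geq e^{-\zeta}2^{-4k}$, and so
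\[
\xi\leq C(k+\zeta).
\]

Let $L=(k+\zeta)^{-1/3}\in[2,1/k]$. The probability measure $d\nu_L=\frac{Lk}\pi P^{-1-Lk}dx$ satisfies $\nu_L\leq L\nu$. Let $\bar f(\rho)$ be the mean of $f$ on the circle $|x|=\rho$. Then $\E(f)\geq2\int_0^\infty\bar f'^2P^{-2k}\rho\,d\rho$, and
\begin{align*}
\Big|\int f\,d\nu_L-s\Big|^2&=\Big|\int_0^\infty\bar f'\,(P^{-Lk}-P^{1-\beta})\,d\rho\Big|^2\\
&\leq\E(f)\int_0^\infty(P^{-Lk}-P^{1-\beta})^2P^{2k}\frac{d\rho}\rho\leq\frac{C\E(f)}{Lk}\leq\frac{CE}L .
\end{align*}
The formula for $\Phi_{t+1}'$ gives $\Phi_{t+1}(f)\geq c\min\{|f-1|,\,t(f-1)^2\}$. Hence $\int|f-1|d\nu_L\leq CL(\xi+\sqrt{k\xi})$. Altogether,
\begin{equation}\label{eq:s}
(s-1)^2\leq CE/L+CL^2(\xi+k)\xi\leq C(k+\zeta)^{1/3}(E+\xi).
\end{equation}
In particular $s=1+o(1)$. The first identity in \eqref{eq:plane} can be written as
\[
E+(\beta-1)\xi+\beta\,{\rm Var}_\mu(f)=(e^\zeta-1)s^{2\beta}+(s^{2\beta}-\beta s^2+\beta-1).
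\]
The last bracket is $O((s-1)^2)$, so \eqref{eq:s} gives $E+\xi+{\rm Var}_\mu(f)\leq(1+o(1))\zeta$.

Finally, $A(u-v)\leq E+\beta\|f-1\|^2\leq C\zeta$. By Jensen's inequality, $D(u,v)\leq2-2(1-\xi)^{(t+1)/4}\leq(t+1)\xi/2$, whence $mD(u,v)\leq C\zeta$.
\end{proof}

It remains to make $\zeta\leq C\delta$ by a translation and a dilation. For $u\in\mathcal P$ define
\[
\omega(u)=-\ln\max_{a,x_0}\frac1Z\int u\,w_{a,x_0}^{2t-1}dx\geq0 .
\]
This function is continuous in $L^{2t}$, and invariant under translations and under the dilations that preserve $M$. We have $\omega\leq-\ln s$, with equality when the maximum is attained at $(1,0)$.

\begin{lemma}\label{lem:aubin}
If $u\in\mathcal P$ and $k+\delta$ is small enough, then $\omega(u)\leq C(k+\delta)$.
\end{lemma}
\begin{proof}
Let $\mathbb D_\rho=\{|x|<\rho\}$. After a translation and a dilation, $\mathbb D_1$ carries the largest mass of $u^{2t}$ among all unit discs, and this mass is $Z/18$. Nine unit discs cover $\mathbb D_2$, so $\int_{\mathbb D_2}u^{2t}dx\leq Z/2$.

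For almost every $\rho\in(1,2)$, let $L_\rho=\max_{|x|=\rho}u$ and $z=(u-L_\rho)_+1_{\mathbb D_\rho}\in H_0^1(\mathbb D_2)$. Then $0\leq z\leq u$, $A(u-z)=A(u)-A(z)$ and $M(u-z)\geq1/2$. Applying the GNS inequality to $z$ and to $u-z$, we find
\begin{equation}\label{eq:z}
M(z)^{2k}\leq A(z)U^{2\beta-2}\leq(1+\delta)^{2\beta}-2^{-2k}\leq C(k+\delta).
\end{equation}
Since $M(z)^{2k}=(M(z)^{1/2t})^{2\beta}$, the norm $\|z\|_{2t}$ is small. As $u\leq L_\rho+z$ on $\mathbb D_1$ and $\|u\|_{L^{2t}(\mathbb D_1)}=(Z/18)^{1/2t}$, we get $L_\rho\geq1/2$.

Integrate the bound $L_\rho^3\leq C\int_{|x|=\rho}(u^3+u^2|\na u|)$ over $\rho\in(1,2)$. Using $\|u\|_{L^4(\mathbb D_2)}\leq CU$ and $\|\na u\|_2\leq CU^{1-\beta}$, we obtain $c\leq U^3+U^{1-2k}$. So $U\geq c$, and \eqref{eq:plane} and \eqref{eq:z} give
\[
\|\na u\|_2^2\leq Ck,\qquad\|\na z\|_2^2\leq Ck(k+\delta).
\]
The Moser--Trudinger inequality \cite{Mo} gives $\int_{\mathbb D_2}e^\phi dx\leq Ce^{C\|\na\phi\|_2^2}$ for $\phi\in H^1_0(\mathbb D_2)$. Therefore
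\[
Z/18\leq L_\rho^{2t}\int_{\mathbb D_2}e^{4tz}dx\leq CL_\rho^{2t}e^{Ct(k+\delta)},\qquad\text{so}\qquad L_\rho\geq1-C(k+\delta).
\]

Let $\phi$ be $u$ or $f$, so that $u\leq\phi\leq f$. The one-dimensional Sobolev inequality on circles and the variance bound of Lemma \ref{lem:gap} give
\[
1-C(k+\delta)\leq\int_1^2\max_{|x|=\rho}\phi\;d\rho\leq\int\phi\,d\mu+C\E(\phi)^{1/2}\leq s+C\E(\phi)^{1/2}.
\]
First take $\phi=u$. Since $\E(u)\leq Ck$, we get $\zeta\leq C(\sqrt k+\delta)$. Hence Lemma \ref{lem:tail} applies to $u/U$, and yields $U\leq2$ and $\E(f)\leq Ck\zeta$. Now take $\phi=f$. This gives $\zeta\leq C(k+\delta+\sqrt{k\zeta})$, and therefore $\omega\leq\zeta\leq C(k+\delta)$.
\end{proof}

\begin{lemma}\label{lem:taylor}
There is $c_1>0$ such that, for $k$ small enough, every $u\in\mathcal P$ with $\omega(u)\leq c_1k$ and $\delta\leq c_1k$ satisfies $\omega(u)\leq C\delta$.
\end{lemma}
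\begin{proof}
Here $o(1)$ tends to zero with $k+c_1$. We may assume that the maximum defining $\omega$ is attained at $(1,0)$. Then $s=e^{-\omega}$ and $\zeta\leq2\beta(\omega+\delta)\leq Cc_1k$. By \eqref{eq:orth}, $r=f/s-1$ is orthogonal to $V$. Lemma \ref{lem:tail}, applied to $u/U$, and Lemma \ref{lem:gap} give
\[
U/s=1+o(1),\qquad 9\|r\|^2\leq\E(r)\leq(2+o(1))k\zeta .
\]
Since $1+2t\omega\leq e^{2t\omega}=\int(1+r)^{2t}d\mu$, Taylor's formula yields
\begin{equation}\label{eq:taylor}
\omega\leq t\|r\|^2+t^2\int r_+^3(1+r)^{2t-3}d\mu .
\end{equation}
We claim that the last term is $o(1)\zeta$.

By \eqref{eq:Aup} and stereographic projection, $\varphi=vr$ has squared norm at most $Ck\zeta\leq Ck^2$ in $H^1(S^2)$. The Sobolev embedding and the Moser--Trudinger inequality on $S^2$ then give
\[
\int\varphi^{12}P^{-2}dx\leq C(k\zeta)^6,\qquad\int e^{\tau|\varphi|}P^{-2}dx\leq Ce^{C\tau^2k^2}\quad(\tau>0).
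\]
By the Cauchy--Schwarz inequality, $\int r^6d\mu=Z^{-1}\int\varphi^6P^{4k-2}dx\leq C(k\zeta)^3$. On $\{P\leq e^{4t}\}$ we have $|r|\leq C|\varphi|$, while $\mu(P>e^{4t})\leq e^{-4t}$. Thus $\int_{\{r\leq1\}}e^{4tr}d\mu\leq C$. So the set $\{r\leq1\}$ contributes at most $Ct^2(k\zeta)^{3/2}\leq C\sqrt{c_1}\,\zeta$ to the last term of \eqref{eq:taylor}.

The set $\{r>1\}$ contributes at most $t^24^tM(vr_+)$. We have $A(vr_+)\leq C\zeta$ by \eqref{eq:Aup}, and $\|r_+\|_{L^{t+1}(\nu)}\leq U/s\leq2$. The GNS inequality gives $M(vr_+)\leq(C\zeta)^{(t-1)/2}$. Since $\zeta\leq Ck$, this contribution is also $o(1)\zeta$, and the claim follows.

We conclude that $\omega\leq(\frac29+o(1))\zeta\leq(\frac89+o(1))(\omega+\delta)$.
\end{proof}

\begin{proposition}\label{prop:plane}
There are universal constants $T\geq3$ and $c,C>0$ such that \eqref{eq:main} holds when $n=2$, $t>T$, $u\geq0$ and $\deGNS[u]\leq c$.
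\end{proposition}
\begin{proof}
By \eqref{eq:Delta}, $\delta\leq\Delta$ on $\mathcal P$. By Lemma \ref{lem:taylor}, the hypothesis of Lemma \ref{lem:path} therefore holds with $d=\omega$, $d_*=c_1k$ and $\Delta_*=c_2k$, for a small $c_2\leq c_1$.

Both sides of \eqref{eq:main} are invariant under multiplication, translation and dilation. So let $u$ be normalized; then $\Delta(u)\leq C\delta$. If $\Delta(u)<c_2k$, Lemmas \ref{lem:path} and \ref{lem:taylor} give $\omega\leq C\delta$. Otherwise $k\leq C\delta$, and Lemma \ref{lem:aubin} gives the same bound.

Now move $u$ so that $s=e^{-\omega}$, and then divide it by $U$. The new function has $\zeta\leq C\delta$ and $B=1$. By Lemma \ref{lem:tail} it has $A\geq1/2$ and satisfies \eqref{eq:main} with $w=v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:end}

Fix $T$ as in Proposition \ref{prop:plane}. The constants of Proposition \ref{prop:bounded} are now universal, and $t\leq T$ whenever $n\geq3$.

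\step{Step 1: The estimate.} If $\beta\deGNS[u]\geq c$, take $w=0$. Otherwise normalize $u$, so that $1\leq A(u)=B(u)\leq2$ and $\Delta(u)\leq C\beta\deGNS[u]$. The function $|u|$ has the same deficit. By Propositions \ref{prop:bounded} and \ref{prop:plane}, some $w\in\M$ satisfies
\[
A(|u|-w)+m_*D(|u|,w)\leq C\beta\deGNS[u].
\]
To remove the absolute value we separate the two signs, as in \cite{CFMP,Ng,DEFFL}. Replacing $u$ by $-u$ if necessary, assume $M(u_-)\leq1/2$. The deficit $\Delta(u)$ is the sum of the values of $nA+mB-NM$ at $u_+$ and at $u_-$. By Lemma \ref{lem:slack}, both values are nonnegative, $M(u_-)\leq\Delta(u)$, and
\[
A(u_-)+m_*B(u_-)\leq2\Delta(u)+4M(u_-)\leq6\Delta(u).
\]
Since $A(u-|u|)=4A(u_-)$ and $D(u,|u|)=4B(u_-)$, estimate \eqref{eq:main} follows from the triangle inequality.

\step{Step 2: Optimality.} We use functions $u_R=v+z_R$, with $R\to\infty$, of two kinds.
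\begin{itemize}
\item[(a)] $z_R=z(\cdot-Re_1)$ for a positive $z\in\M$. Then $(A,B,M)(u_R)\to(1,1,1)+(A,B,M)(z)$. This two-bubble test is used for the Sobolev inequality in \cite{Ko,ZZ}.
\item[(b)] $z_R=(\ep R^{-n})^{1/(t+1)}v(\cdot/R)$ with $\ep>0$. Then $(A,B,M)(u_R)\to(1,1+\ep,1)$.
\end{itemize}
In both cases $u_R^{(t+1)/2}-v^{(t+1)/2}-z_R^{(t+1)/2}\to0$ in $L^2$.

When the relative position or the relative scale of two extremals diverges, the angle in $L^2$ between their gradients tends to $\pi/2$. So does the angle between their $(t+1)/2$-th powers. Hence, uniformly in $w\in\M$, the function $w$ is asymptotically orthogonal to at least one of $v$ and $z_R$.

Take (a) with $z=v$. Each of the two quotients in \eqref{eq:main} is then at least $1/2-o(1)$, uniformly in $w$. By \eqref{eq:ABM}, $(1+\deGNS[u_R])^q\to2^{2/N}$, so $\lim\deGNS[u_R]\leq1/N\leq1/\beta$. As $t/(t-1)=\beta/2$, this forces $C\geq1$ for the first term, and for the second term if $m\geq1$.

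If $0<m<1$, take (b) with $\ep=1$. The second quotient is again at least $1/2-o(1)$, and now $\lim\deGNS[u_R]\leq m/\beta$. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}

We may take $u$ normalized, with $\deGNS[u]\leq1$. Since $B(u-w)\leq2^{t+1}D(u,w)$, Theorem \ref{thm:1} and \eqref{eq:ABM} give $w\in\M$ with
\[
M(u-w)^\gamma\leq A(u-w)^{n/N}B(u-w)^{m/N}\leq C(n,t)\,\deGNS[u].
\]

For optimality use (a), with an extremal $z$ such that $M(z)=\ep$ and $A(z)=B(z)=\ep^\gamma$. Then $\lim\deGNS[u_R]\leq\ep^\gamma$. For small $\ep$, the extremals that are at least as close to $u_R$ in $L^{2t}$ as $v$ is have parameters in a compact set independent of $R$. They are therefore negligible near $Re_1$, and $\liminf\lambda_{\rm GNS}[u_R]\geq\ep/(1+\ep)$. Letting $\ep\to0$ excludes every exponent below $\gamma$. \qed

\section{Proof of Theorem \ref{thm:2}}

In this section all constants are universal. Let $\mathsf d(u)$ be the left-hand side of \eqref{eq:second}, and let $\Lambda=\ln(e+n/m)$. For normalized $u$ we have
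\[
\hatde[u]/\|v\|_{2t}^q=\Delta/N,\qquad A(u)=B(u)=1+\Delta/N,
\]
and $N$ is comparable to $t/(t-1)$. So we must show that the supremum of $\mathsf d/\Delta$ is comparable to $\Theta$. Since $\mathsf d(u)\leq C(1+\Delta)$, for the upper bound we may assume that $\Theta\Delta$ is smaller than a suitable constant.

\step{Step 1: The cost of a change of scale.} Let $w=b\,v_{a,x_0}$ with $b>0$. Consider the unit vectors of $L^2$ in the directions of $\na w$ and of $w^{(t+1)/2}$. By the formula for the variance of a Beta law, their derivatives in $\ln a$ have squared norms
\[
\frac{(n+2)(N-2)}{4(\beta+1)}\qquad\text{and}\qquad\frac{n(N-2)}{4\beta}.
\]
Consequently
\begin{equation}\label{eq:scale}
A(w-v_{1,x_0})+D(w,v_{1,x_0})\leq C\Big[\big(\sqrt{A(w)}-1\big)^2+\big(\sqrt{B(w)}-1\big)^2+n\gamma\ln^2a\Big].
\end{equation}

\step{Step 2: The upper bound outside Case II.} If $t\leq T$ and $m\geq\ep_1n$, Proposition \ref{prop:bounded} already gives $\mathsf d(u)\leq C\Delta$.

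If $t>T$, then $n=2$, and $\Theta$, $1/m$ and $1/\gamma$ are comparable to $t$. Theorem \ref{thm:1} gives $w=b\,v_{a,x_0}$, necessarily with $b>0$, such that $A(u-w)\leq C\Delta$ and $D(u,w)\leq Ct\Delta$. Hence $|\ln A(w)|\leq C\sqrt\Delta$ and $|\ln B(w)|\leq C\sqrt{t\Delta}$. Since $A(w)=b^2$ and $B(w)=b^{t+1}a^{-2}$, we get $|\ln a|\leq Ct\sqrt\Delta$. Now \eqref{eq:scale} gives $\mathsf d(u)\leq Ct\Delta$.

\step{Step 3: The upper bound in Case II.} We keep the notation of the proof of Proposition \ref{prop:bounded}. By \eqref{eq:local}, $\psi(\lambda_2)\leq C\Delta/m\leq C\Theta\Delta$, so $1/2\leq\lambda_2\leq2$. The normalization $\lambda_2(B_1+B_2)=1+\Delta/N$ can be rewritten as
\[
(\lambda_2-1)M_1=\Delta/N-\lambda_2(B_1-M_1)-(\lambda_2B_2-M_2).
\]
From \eqref{eq:B1}, \eqref{eq:J} and \eqref{eq:local},
\[
|B_1-M_1|\leq C\big(\Delta/m+\sqrt{\Delta/n}\big).
\]
If $M_2>0$, Lemma \ref{lem:slack} and \eqref{eq:local} give $mM_2\,\psi(\lambda_2B_2/M_2)\leq C\Delta$ and $M_2\ln(1/M_2)\leq C\Delta$. The latter implies $M_2\leq C\Delta/\ln(1/\Delta)\leq C\Delta/\Lambda$, because $1/\Delta\geq2\Theta$ and $\ln(2\Theta)\geq c\Lambda$. By \eqref{eq:psi},
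\[
|\lambda_2B_2-M_2|\leq C\Big(\sqrt{\frac{M_2\Delta}m}+\frac\Delta m\Big)\leq C\Big(\frac\Delta{\sqrt{m\Lambda}}+\frac\Delta m\Big),
\]
and this is trivial if $M_2=0$. Altogether,
\[
|\ln a|\leq C|\lambda_2-1|\leq C(\sqrt\Delta+\Theta\Delta)/\sqrt n,\qquad\text{so}\qquad n\ln^2a\leq C\Theta\Delta .
\]
For $w=w_{a,x_0}$ we have $A(w)=\lambda_1$ and $B(w)=\lambda_2$, so the right-hand side of \eqref{eq:scale} is at most $C\Theta\Delta$. Since $1/m_*\leq\Theta$, Proposition \ref{prop:bounded} gives $\mathsf d(u)\leq C\Theta\Delta$.

\step{Step 4: A criterion for the lower bound.} After normalization, the examples of \S\ref{sec:end} show that $\sup\mathsf d/\Delta\geq c/m_*$. For any fixed $n_0$ and $c_0$, this settles the cases $n\leq n_0$ and $m\geq c_0n$. From now on $n$ is large and $m/n$ is small.

Take $u_R$ of kind (a) or (b), with $B(z_R)\leq1/16$, and let $\hat u_R=b_R\,u_R(a_R\,\cdot)$ be its normalization. Denote by $A,B,M$ the limits of the three functionals at $u_R$, and by $a,\Delta$ the limits of $a_R,\Delta(\hat u_R)$. The ratio $AM/B^2$ is invariant under multiplication, and dilation by $a$ multiplies it by $a^2$. Hence
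\begin{equation}\label{eq:a}
1+\frac\Delta N=A^{n/N}B^{m/N}M^{-\gamma},\qquad a^2=\frac{B^2}{AM}\Big(1+\frac\Delta N\Big)^{-1}.
\end{equation}

We claim that, for a universal $C_0\geq1$,
\begin{equation}\label{eq:crit}
\ln a\geq C_0/\sqrt n\quad\Longrightarrow\quad\liminf_{R\to\infty}\mathsf d(\hat u_R)\geq3/4 .
\end{equation}
Under the probability density proportional to $v^{t+1}$, the variable $|x|^2$ is a quotient of independent Gamma variables with shapes $n/2$ and $N/2-1$. So $\ln|x|$ has variance at most $C/n$, and the dilation shifts it by $\ln a$. By Chebyshev's inequality, for large $C_0$ the cosine of the angle between $v_{a,0}^{(t+1)/2}$ and $v^{(t+1)/2}$ is at most $1/4$. By the Hardy--Littlewood rearrangement inequality, translating $v$ does not increase this cosine. The part $z_R$ contributes at most $\sqrt{B(z_R)}\leq1/4$. So the cosine of the angle between $\hat u_R^{(t+1)/2}$ and any $v_{1,x_0}^{(t+1)/2}$ is at most $1/2+o(1)$. This proves \eqref{eq:crit}.

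\step{Step 5: The term $\sqrt n/m$.} Take (b) with $\ep=4C_0/\sqrt n\leq1/16$. By \eqref{eq:a}, $\Delta\leq m\ep$ and $a^2\geq1+\ep$. So \eqref{eq:crit} applies, and $\sup\mathsf d/\Delta\geq c\sqrt n/m$.

\step{Step 6: The logarithmic term.} If $m\leq\Lambda$, this term is at most $\sqrt n/m$. Assume $m>\Lambda$, and set
\[
\tau=\sqrt{\Lambda/m}<1,\qquad \ep=\frac{4C_0}{\tau\sqrt n}\leq4C_0\sqrt{m/n}\leq\frac1{32}.
\]
Note that $\ln(1/\ep)\leq\Lambda=m\tau^2$. Take (a) with $M(z)=\ep$ and $B(z)=\ep(1+\tau)$. Then $A(z)=\ep\sigma$, where $\sigma^n=\ep^{-2}(1+\tau)^{-m}$, and so $|\ln\sigma|\leq2m\tau/n$. By the equality case of Lemma \ref{lem:slack},
\[
nA(z)+mB(z)-NM(z)=\ep\big[n\psi(\sigma)+m\psi(1+\tau)+2\ln(1/\ep)\big]\leq C\ep\Lambda .
\]
The arithmetic--geometric mean inequality in \eqref{eq:a} gives $1+\Delta/N\leq(1+\ep)^{2/N}(1+C\ep\Lambda/N)$. Hence $\Delta\leq C\ep\Lambda$. Moreover,
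\[
2\ln a=2\ln\Big(1+\frac{\ep\tau}{1+\ep}\Big)-\ln\Big(1+\frac{\ep(\sigma-1)}{1+\ep}\Big)-\ln\Big(1+\frac\Delta N\Big)\geq\ep\tau\Big(1-\frac{Cm}n\Big)\geq\frac{2C_0}{\sqrt n}.
\]
By \eqref{eq:crit}, $\sup\mathsf d/\Delta\geq c/(\ep\Lambda)\geq c\sqrt{n/(m\Lambda)}$. This completes the proof of Theorem \ref{thm:2}. \qed

\end{document}
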